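\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{notation}[equation]{Notation}
\newtheorem{rem}[equation]{Remark}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\Sn}{\mathbb{S}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\pic}{\mathfrak{pic}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\map}{map}

\title[Periodicity and self-duality]{Periodicity and Spanier--Whitehead self-duality for higher real $K$-theories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

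\begin{abstract}
Let $E$ be Lubin--Tate theory of height $n$ at a prime $p$, and let $F$ be a finite subgroup of the Morava stabilizer group. Beaudry, Goerss, Hopkins and Stojanoska identified the $K(n)$-local dual of $E^{hF}$ with a suspension of $E^{hF}$ at heights $2$ and $p-1$. We give such a formula at every height when $F$ contains no automorphism of the formal group of order $p^2$. We also give one for every $F$ when $n=p(p-1)$, $n=2p(p-1)$, or $(p,n)=(2,8),(3,18)$. At $p=2$ we prove that this list is complete, so higher real $K$-theories are not always self-dual as modules. The main input is a bound on the equivariant $J$-homomorphism, valid at all primes. It also shows that $E^{hC_{p^k}}$ is $2p^{k+n/(p-1)}$-periodic, and it proves the upper bound in a conjecture of Bhattacharya and Chatham.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

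Higher real $K$-theories are the pieces from which one hopes to assemble the $K(n)$-local sphere, and the resolutions known at low heights also involve their duals. We would therefore like to know what these duals are. Let us set up the question.

Fix a prime $p$. Let $E$ be the Lubin--Tate spectrum of the Honda formal group of height $n$ over $\FF_{p^n}$. Let $\Sn$ be the automorphism group of the formal group and $\GG=\Sn\rtimes\mathrm{Gal}(\FF_{p^n}/\FF_p)$. Write $D$ for duality in the $K(n)$-local category. For a finite subgroup $F\subseteq\GG$, we say that $E^{hF}$ is \emph{self-dual with shift $s$} if
\[
D(E^{hF})\simeq\Sigma^sE^{hF}
\]
as $E^{hF}$-modules.

Beaudry, Goerss, Hopkins and Stojanoska \cite{BGHS} proved that $DE$ is $E$ twisted by the inverse of a dualizing sphere. For certain subgroups they identified this sphere with that of the adjoint representation, and Clausen \cite{Clausen} has since done so in general. What remains is to decide whether the twist is a suspension, and which one. This is a problem about the $J$-homomorphism from representations of $F$ to $\Pic(E^{hF})$.

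In \cite{BGHS} it is solved for central subgroups, at height $p-1$, and at height $2$, where the answer is due to Behrens \cite{Behrens} and Bobkova \cite{Bobkova}. At $p=2$, Moreno Del Angel \cite{Moreno} added $C_4$ at heights $4$ and $8$, and $C_8$ at height $4$. He asked whether a shift always exists.

To state our results, put $f=n/(p-1)$. Given $F$, let $G$ be the Sylow $p$-subgroup of $F\cap\Sn$ and let $q=[F\cap\Sn:G]$. By \cite{Hewett}, either $G$ is cyclic of order $p^k$ with $\varphi(p^k)\mid n$, or else $p=2$, $n\equiv2\pmod4$ and $G=Q_8$. Call the height \emph{exceptional} if
\[
n=p(p-1),\qquad n=2p(p-1),\qquad\text{or}\qquad (p,n)\in\{(2,8),(3,18)\}.
\]

\begin{thm}\label{thm:dual}
Suppose that $G$ has no element of order $p^2$, or that $n$ is exceptional. Then $E^{hF}$ is self-dual. Any integer $s\equiv-n^2\pmod{2q}$ satisfying the relevant condition below is a shift:
\begin{enumerate}
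\item $s=-n^2$, if $|G|\le2$;
\item $s\equiv f^2(p^{f+1}-1)\pmod{2p^{f+1}}$, if $|G|=p>2$;
\item $s\equiv f^2(p^{n/p+1}-1)\pmod{2p^{f+k}}$, if $G=C_{p^k}$ with $k\ge2$;
\item $s\equiv44\pmod{64}$, if $G=Q_8$.
\end{enumerate}
\end{thm}

Such an $s$ exists by the Chinese Remainder Theorem. Cases (1) and (4) come from \cite{BGHS}. Case (2) with $f=1$ recovers the shift $-n^2(2p+1)$ found there, and case (3) at $p=2$ recovers the shifts of \cite{Moreno}. The other instances appear to be new. For example, writing the height as a subscript,
\[
D(E_6^{hC_9})\simeq\Sigma^{234}E_6^{hC_9}\quad(p=3),\qquad
D(E_8^{hC_{16}})\simeq\Sigma^{1984}E_8^{hC_{16}}\quad(p=2).
\]

At the prime $2$ there are no further cases.

\begin{thm}\label{thm:converse}
Let $p=2$. Then $E^{hF}$ is self-dual if and only if $F\cap\Sn$ has no element of order $4$ or $n\in\{2,4,8\}$.
\end{thm}

Thus the question of \cite{Moreno} has a negative answer, and the first counterexample is $E_6^{hC_4}$. We do \emph{not} prove the converse of Theorem~\ref{thm:dual} at odd primes. We reduce it to the assertion that the period in the next theorem is the least one for $C_{p^2}$, and we prove that assertion only for $p=2$.

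Both theorems rest on the following result. Write $R(G)$ for the complex representation ring, $I$ for its augmentation ideal, and $\rho$ for the regular representation.

\begin{thm}\label{thm:period}
Let $n$ be even and let $G\subseteq\Sn$ be a nontrivial finite $p$-group.
\begin{enumerate}
\item If $V\in(\rho)+I^{n+1}$, then $S^V\wedge E\simeq E$ as $G$-equivariant $E$-modules.
\item If $G=C_{p^k}$, then $E^{hG}$ is $2p^{f+k}$-periodic.
\item If $G=C_{p^k}$, then the $p^{f+k-1}$-fold sum of any complex vector bundle is $E^{hG}$-orientable.
\end{enumerate}
\end{thm}

The parity hypothesis excludes only $G=\{\pm1\}$ at $p=2$ and odd heights, which is covered by \cite{HS}. At $p=2$, part (2) is a theorem of Duan, Hill, Li, Liu, Shi, Wang and Xu \cite{Duan}, proved using Real bordism. At odd primes it was known for $n=p-1$ by work of Hopkins and Miller; see \cite{HMS}. Hill, Hopkins and Ravenel have announced a calculation for $C_p$ at higher heights, which to our knowledge is unpublished. For $k=1$, Bhattacharya and Chatham \cite{BC} proved part (3) with $p^{p^f-1}$ in place of $p^f$, and conjectured that the optimal value is $p^f$.

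The method of \cite{BGHS} bounds the kernel of $J$ using a vanishing line in the Picard spectral sequence. We instead keep the whole map of spectra $ku\to\Sigma gl_1E$. Ando, Hopkins and Rezk \cite{AHR} showed how to study such maps by chromatic localization, and Senger \cite{Senger} applied their method to complex orientations at height $2$. Our observation is that $ku$ sees only heights $0$ and $1$, where $G$ has no higher cohomology. So each layer of the fracture cube of $L_ngl_1E$ costs at most one power of $I$, and half of the layers cost nothing.

\subsection*{Organization of the paper}
Section~\ref{sec:pic} contains some reductions. The bound on the $J$-homomorphism is proved in Section~\ref{sec:units}, and Theorem~\ref{thm:period} is deduced in Section~\ref{sec:cyclic}. Section~\ref{sec:formula} locates $DE$ in the Picard group for every cyclic $p$-group. Theorems~\ref{thm:dual} and~\ref{thm:converse} are proved in Sections~\ref{sec:selfdual} and~\ref{sec:failure}.

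\section{Invertible equivariant modules}\label{sec:pic}

\begin{notation}
Group actions are Borel actions, except in the proof of Theorem~\ref{thm:sharp}. Let $\mm\subset E_0$ be the maximal ideal, and let $\DD$ be the division algebra whose maximal order has unit group $\Sn$. Let $\Pic_F(E)=\pi_0\pic(E)^{hF}$ be the group of invertible $F$-equivariant $E$-modules, written additively. Galois descent identifies it with $\Pic(E^{hF})$. By Tate vanishing, $DE$ corresponds to $D(E^{hF})$ under this identification; see \cite[\S12]{BGHS}.

A virtual real representation $W$ is a \emph{period} if $[S^W\wedge E]=0$. We define
\[
J\colon R(F)\to\Pic_F(E),\qquad J(V)=[S^V\wedge E],
\]
and put $\iota=J(1)=[\Sigma^2E]$. An equivariant map $S^W\to M$ to an invertible module is a \emph{generator} if its underlying class generates $\pi_*M$. A generator exists exactly when $[M]=[S^W\wedge E]$.
\end{notation}

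\begin{rem}[{\bf Linearity is automatic}]\label{rem:linear}
Every self-map of the spectrum $E$ preserves $\mm$, since $E^0E=E_0[[\GG]]$. So a self-equivalence sends $1$ to a unit. Hence, if $M$ is an invertible module, any equivalence $S^W\wedge E\to M$ of spectra with $F$-action restricts to a generator on $S^W$. This applies to $M=DE$, because $\pi_*DE\cong\pi_*\Sigma^{-n^2}E$ as Morava modules \cite{Strickland}.
\end{rem}

\begin{lem}\label{lem:forms}
Let $G$ be a cyclic $p$-group or $Q_8$. Suppose $G$ acts faithfully on two formal groups of height $n$ over finite fields. Then the two Lubin--Tate theories have the same periods.
\end{lem}

\begin{proof}
Let $E'$ be one of the theories, with residue field $\kappa$. Let $\bar E$ be its extension to $\bar\kappa$, which is obtained by base change along spherical Witt vectors. A basis of $\bar\kappa$ over $\kappa$ gives an equivalence of equivariant $E'$-modules
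\begin{equation}\label{eq:basechange}
\bar E\simeq L_{K(n)}\textstyle\bigvee E'.
\end{equation}
A unit of $\pi_*\bar E$ has a unit among its coordinates. Thus $E'$ and $\bar E$ have the same periods.

Over $\bar\kappa$ both formal groups become the Honda group. The two embeddings $G\to\DD^\times$ are conjugate by the Skolem--Noether theorem. Finally, conjugation by any element of $\DD^\times$ is realized by an automorphism of $\bar E$, since Frobenius acts on $\Sn$ as conjugation by a uniformizer.
\end{proof}

\begin{lem}\label{lem:sylow}
Let $F$, $G$ and $q$ be as in the introduction. If $E^{hG}$ is self-dual with shift $s$, and $s\equiv-n^2\pmod{2q}$, then so is $E^{hF}$.
\end{lem}

\begin{proof}
Put $F_0=F\cap\Sn$, and let $w\in\pi_s(DE)^{hG}$ be a generator. The group $F_0$ acts on $E_2/\mm$ through a character of order $q$. It therefore acts trivially on the line $\pi_sDE/\mm\cong E_{s+n^2}/\mm$.

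The quotient $F/F_0$ acts semilinearly on this line and faithfully on $\FF_{p^n}$. By independence of characters, there is a $c\in\FF_{p^n}$ with $\sum_{\sigma\in F/F_0}\sigma(c\bar w)\ne0$. Lift $c$ to $\pi_0E^{hG}$ by taking the norm of a lift of $c^{1/|G|}$. The transfer of $cw$ to $\pi_s(DE)^{hF}$ reduces to $q$ times this sum, so it is a generator.
\end{proof}

\section{Maps from $ku$ to the units of Lubin--Tate theory}\label{sec:units}

In this section $n$ is even, $G\subseteq\Sn$ is a finite $p$-group, and $g=gl_1E$.

\begin{notation}
Give $ku$ the trivial action. For a spectrum $X$ with $G$-action put
\[
\cK_i(X)=\pi_i\map(ku,X)^{hG}.
\]
Then $\cK_*(X)$ is a graded module over $ku^{-*}(BG)$, and hence over $R(G)$. Fiber sequences in $X$ give long exact sequences of modules. Let $\beta\in\pi_2ku$ be the Bott class. A bundle of virtual dimension zero lifts to $\tau_{\ge2}ku\simeq\Sigma^2ku$, so
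\begin{equation}\label{eq:bott}
\text{every element of $I$ maps into }\beta\cdot ku^2(BG).
\end{equation}
\end{notation}

\begin{thm}\label{thm:key}
We have $\beta^{n/2+1}I^{n/2}\,\cK_{-1}(g)=0$. Consequently $I^{n+1}$ and $\beta I^n$ annihilate $\cK_{-1}(g)$.
\end{thm}

\subsection{Chromatic localizations of the units}
We use three known results. For a nonempty set $S=\{i_0<\dots<i_j\}\subseteq\{0,\dots,n\}$, write $L_S=L_{K(i_0)}\cdots L_{K(i_j)}$.

\begin{enumerate}
\item[(a)] The fiber $\mathfrak d$ of $g\to L_ng$ has $\pi_i\mathfrak d=0$ for $i>n$. This is \cite[Theorem 4.11]{AHR}, which holds for the units of any $L_n$-local $E_\infty$-ring. See also \cite{BCSY}.

\item[(b)] For any $X$, the spectrum $L_nX$ is naturally the limit of a punctured cube with vertices $L_SX$ \cite{AB}. So $L_nX$ has a natural finite filtration with layers
\[
\Sigma^{-j}\prod_{|S|=j+1}L_SX,\qquad 0\le j\le n.
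\]

\item[(c)] For $i\ge1$, the Bousfield--Kuhn functor recovers $L_{K(i)}X$ functorially from the base point component of $\Omega^\infty X$ \cite{Kuhn}. Subtracting $1$ identifies these components for $g$ and $E$, equivariantly. Hence $L_Sg\simeq L_SE$ as spectra with $G$-action whenever $S\ne\{0\}$.
\end{enumerate}

For an $E$-module $M$ and $1\le i\le n$, the spectrum $L_{K(i)}M$ is the completion of $M[u_i^{-1}]$ at $(p,u_1,\dots,u_{i-1})$, where $u_n=1$ \cite{Hovey}. By induction on $|S|$, the ring spectrum $L_SE$ is even, and $\pi_0L_SE$ is Noetherian and flat over $E_0$. The spectrum $L_{\{0\}}g$ is also even.

\subsection{The vertices of the cube}

\begin{lem}\label{lem:trace}
The ring $B=\pi_0(E\wedge KU)$, with $G$ acting through $E$, contains an element of trace $1$.
\end{lem}

\begin{proof}
By Galois theory of commutative rings \cite[\S1]{CHR}, it suffices to show that $G$ acts freely on the geometric points of $\mathrm{Spec}\,B$. Such a point is a map $E_0\to\Omega$ to a field, together with an isomorphism of the resulting formal group with $\widehat\GG_m$.

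Suppose $h\in G$ fixes the point. Let $A\subseteq\Omega$ be the image of $E_0$, a local ring with the same residue field as $E_0$. Then $h$ induces an automorphism of the formal group over $A$, which reduces to $h$ over the residue field. Over $\Omega$ this automorphism is compatible with the isomorphism to $\widehat\GG_m$, so it is the identity. It is therefore the identity over $A$, and $h=1$.
\end{proof}

\begin{lem}\label{lem:vertex}
For every $S$, the group $\cK_i(L_Sg)$ vanishes for odd $i$ and is annihilated by $I$ for even $i$.
\end{lem}

\begin{proof}
Put $Y=\map(ku,L_Sg)$. We will show that $Y$ is even and that $H^t(G,\pi_*Y)=0$ for $t>0$. Then $\cK_*(L_Sg)$ injects into $\pi_*Y$, on which a representation acts by its dimension. This gives both claims.

If $\min S\ge2$, then $Y=0$, because $ku$ is $K(i)$-acyclic for $i\ge2$. If $\min S=0$, then $L_Sg$ is rational and even, and hence so is $Y$.

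Suppose $\min S=1$ and put $R=L_SE$. Since $R$ is $K(1)$-local, (c) gives $Y\simeq\map(KU,R)$. So $\pi_*Y$ is a $B$-module with a semilinear $G$-action. By Lemma~\ref{lem:trace} its identity map is a trace, and its higher cohomology vanishes.

For evenness, let $B_R=\pi_0(R\wedge KU)$. This ring is flat over $R_0$ by Landweber exactness. The formal group over $R_0/p$ has height exactly one. By Lazard's theorem, $B_R/p$ is the union of a sequence of finite \'etale covers of $R_0/p$. Each inclusion in the sequence splits as a map of modules, so $B_R/p$ is projective over $R_0/p$. The universal coefficient spectral sequence now gives
\[
\pi_*(Y/p)\cong\mathrm{Hom}_{R_0/p}(B_R/p,\ R_*/p),
\]
which is even. As $Y$ is $p$-complete, $Y$ is even.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:key}]
The $j$th layer in (b) contributes $\prod_{|S|=j+1}\cK_{j-1}(L_Sg)$ to $\cK_{-1}(L_ng)$. By Lemma~\ref{lem:vertex}, this is zero for even $j$ and is annihilated by $I$ for odd $j$. There are $n/2$ odd integers in $[0,n]$. Thus $I^{n/2}\cK_{-1}(L_ng)=0$.

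It follows that every element of $I^{n/2}\cK_{-1}(g)$ lifts to $\cK_{-1}(\mathfrak d)$. Multiplication by $\beta^{n/2+1}$ carries the lift into $\cK_{n+1}(\mathfrak d)$. That group is zero by (a), since $ku$ is connective and homotopy fixed points preserve upper bounds on homotopy groups. The last assertion follows from \eqref{eq:bott}.
\end{proof}

\section{Periodicity and orientability}\label{sec:cyclic}

For $G=C_{p^k}$ we fix a faithful character $x$. Then $R(G)=\ZZ[x]/(x^{p^k}-1)$ and $I=(x-1)$.

\begin{lem}\label{lem:order}
Let $G=C_{p^k}$ and $e\ge1$. Then $p^{k+e-1}\in(\rho)+I^{e(p-1)}$.
\end{lem}

\begin{proof}
The quotient of $R(G)$ by this ideal is a finite $p$-group, so we may localize at $p$. Put $z=x-1$, so that $\rho=\sum_l\binom{p^k}{l+1}z^l$.

The series $\sum a_lz^l\in\QQ[[z]]$ with $v_p(a_l)\ge-l/(p-1)$ form a ring, in which every series with constant term $1$ is a unit. The polynomial $\rho/p^k$ lies in this ring, because its $l$th coefficient has valuation $-v_p(l+1)$. Hence so does $p^k/\rho$. The coefficients of $p^k/\rho$ in degrees $l<e(p-1)$ therefore have valuation at least $1-e$. So $p^{k+e-1}/\rho$ is $p$-integral modulo $z^{e(p-1)}$.
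\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:period}]
The complex $J$-homomorphism gives an equivariant map
\[
ku\to\pic(S^0)\to\pic(E).
\]
It is zero on $\pi_0$, since $\Sigma^2E\simeq E$. So it lifts to $\tau_{\ge1}\pic(E)=\Sigma g$ and defines a class $\cJ\in\cK_{-1}(g)$. For $V\in R(G)$, restricting $V\cJ$ along the unit $S^0\to ku$ gives $J(V)$. By Theorem~\ref{thm:key}, $J$ vanishes on $I^{n+1}$.

The map $ku^{hG}\to\pic(E)^{hG}$ commutes with transfers. So $J(\rho)$ is the transfer of the nonequivariant class $[\Sigma^2E]$, which is zero. Since $(\rho)=\ZZ\rho$, this proves (1). Part (2) follows from Lemma~\ref{lem:order} with $e=f+1$.

For (3), let $\xi$ be a bundle over a space $X$. Then $\xi-\dim\xi$ is classified by a map $\tilde\xi\colon\Sigma^\infty_+X\to\Sigma^2ku$. By Lemma~\ref{lem:order} with $e=f$, we can write $p^{f+k-1}=a\rho+V$ with $a\in\ZZ$ and $V\in I^n$.

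Theorem~\ref{thm:key} gives $V\beta\cJ=0$. The composite $(\rho\beta\cJ)\circ\tilde\xi$ is the transfer of the obstruction to $E$-orienting $\xi$, so it is zero too. Thus the bundle of $E$-lines associated to $p^{f+k-1}(\xi-\dim\xi)$ is equivariantly trivial. Taking homotopy fixed points fiberwise gives the orientation.
\end{proof}

\section{The duals of $E^{hF}$: a formula for cyclic groups}\label{sec:formula}

We use the results of \cite{BGHS} and \cite{Clausen} in the following form. It combines \cite[Theorem 11.16 and Proposition 9.14]{BGHS} with Clausen's proof of the linearization hypothesis.

\begin{thm}[Beaudry--Goerss--Hopkins--Stojanoska, Clausen]\label{thm:lin}
Let $G\subseteq\Sn$ be finite. Let $L$ be a $\ZZ[G]$-lattice such that $\QQ_p\otimes L$ is isomorphic to $\DD$ with the conjugation action. Then $DE\simeq S^{-\RR\otimes L}\wedge E$, equivariantly for $G$.
\end{thm}

By Remark~\ref{rem:linear}, this is an equality in $\Pic_G(E)$.

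\begin{notation}
Let $G=C_{p^k}$ with $|G|>2$, so that $n$ is even. Put $m=n/\varphi(p^k)$, so that $f=mp^{k-1}$. Let $\delta=[DE]\in\Pic_G(E)$.

For a positive integer $a$ prime to $p$, the $a$th power map $S^{x^i}\to S^{x^{ai}}$ is equivariant and a $p$-local equivalence. So $J(x^i)$ depends only on $\gcd(i,p^k)$. We may therefore define $c_0,\dots,c_k\in\Pic_G(E)$ by
\[
J(x^i)=\sum_{0\le j\le k,\ p^j\mid i}c_j .
\]
In particular $c_0=J(x)$ and $\iota=c_0+\dots+c_k$.
\end{notation}

By Theorem~\ref{thm:period}, the image of $J$ is a finite $p$-group, so we may use coefficients in $\ZZ_{(p)}$. The equation $J(\rho)=0$ reads
\begin{equation}\label{eq:sum}
p^kc_0+p^{k-1}c_1+\dots+c_k=0.
\end{equation}
For $j\ge1$ the class $c_j$ lies in $J(I)$. Lemma~\ref{lem:order} gives $p^{f+k-1}I\subseteq I^{n+1}$, so
\begin{equation}\label{eq:exp}
p^{f+k-1}c_j=0\qquad(j\ge1).
\end{equation}
Finally, let $N>n$ and let $r$ be any integer. The equation $J(x^{-r}(1-x)^N)=0$ reads
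\begin{equation}\label{eq:rel}
\sum_{j=1}^kB_j(N,r)\,c_j=0,\qquad\text{where}\quad B_j(N,r)=\sum_{i\equiv r\ (p^j)}(-1)^i\binom Ni .
\end{equation}

\begin{prop}\label{prop:delta}
We have
\[
\delta=\frac{nf}2\,c_0=-\frac{f^2}2\,\iota+\frac{mf}2\sum_{j=2}^k(p^{k-1}-p^{k-j})\,c_j .
\]
\end{prop}

\begin{proof}
The character of the conjugation action on $\DD$ is $\mathrm{Trd}(h)\,\mathrm{Trd}(h^{-1})$. The reduced trace is $n$ at the identity, $-f$ on elements of order $p$, and $0$ on the other elements of $G$. Comparing characters, we may take
\[
L=mf\bigl((p-2)\,\ZZ[G]\oplus\ZZ[G/C_p]\bigr)
\]
in Theorem~\ref{thm:lin}. For $p=2$ this is the representation found in \cite{Moreno}. Thus
\[
\RR\otimes L=mn\,\RR[G]-mf\bigl(\RR[G]-\RR[G/C_p]\bigr).
\]
The first term is $(mn/2)\rho$, which is a period. The difference in parentheses is a sum of $\varphi(p^k)/2$ faithful complex characters. This gives $\delta=(nf/2)c_0$.

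By \eqref{eq:sum},
\[
p^{k-1}\bigl((p-1)c_0+\iota\bigr)=\sum_{j=2}^k(p^{k-1}-p^{k-j})c_j .
\]
Multiplying by $mf/2\in\ZZ_{(p)}$ gives the second formula.
\end{proof}

\section{The duals of $E^{hF}$: the self-dual cases}\label{sec:selfdual}

We need a congruence of Weisman \cite{Weisman} and Wilson \cite{Wilson}. For $e,j\ge1$ and all $r$,
\begin{equation}\label{eq:wilson}
B_j\bigl(e\varphi(p^j)+p^{j-1}-1,\ r\bigr)\equiv(-p)^{e-1}\pmod{p^e}.
\end{equation}

\subsection{Groups of order $p^2$}

\begin{lem}\label{lem:p2}
Let $G=C_{p^2}$. Then $p^mc_2=0$ and $p^{m-1}c_2=-p^{f+1}\iota$.
\end{lem}

\begin{proof}
Take $N=n+p-1$ in \eqref{eq:rel}. The congruence \eqref{eq:wilson} applies with $(j,e)=(1,f+1)$ and with $(j,e)=(2,m)$. So there are integers $a$ and $b$ with
\[
(-p)^f(1+pa)\,c_1+(-p)^{m-1}(1+pb)\,c_2=0.
\]
Since $p^{f+1}c_1=0$ by \eqref{eq:exp}, multiplying by $p$ gives $p^mc_2=0$. Hence $p^{m-1}c_2=p^fc_1$. Here the sign is correct because $f\equiv m\pmod 2$ for odd $p$, and it is irrelevant for $p=2$.

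Since $f-1\ge m$, equation \eqref{eq:sum} gives $p^{f+1}\iota=p^{f+1}c_0=-p^fc_1$.
\end{proof}

For $G=C_{p^2}$, Proposition~\ref{prop:delta} says that
\begin{equation}\label{eq:delta2}
\delta=-\frac{f^2}2\,\iota+\frac{m^2p}2(p-1)\,c_2 .
\end{equation}
We also note that
\begin{equation}\label{eq:exceptional}
m-1\le v_p(m^2p/2)\quad\Longleftrightarrow\quad n=mp(p-1)\text{ is exceptional}.
\end{equation}
Indeed, for $p=2$ the inequality is $m\le1+2v_2(m)$, with solutions $m=1,2,4$. For odd $p$ it is $m\le2+2v_p(m)$, with solutions $m=1,2$, and also $m=3$ when $p=3$.

\begin{prop}\label{prop:exceptional}
If $n$ is exceptional and $G=C_{p^k}$ with $k\ge2$, then
\[
\delta=\tfrac12f^2(p^{n/p+1}-1)\,\iota.
\]
\end{prop}

\begin{proof}[Proof for $k=2$]
By \eqref{eq:exceptional} and Lemma~\ref{lem:p2}, the class $(m^2p/2)c_2$ is annihilated by $p$ and equals
\[
-\frac{m^2p}2\,p^{f+2-m}\iota=-\frac{f^2}2\,p^{f-m+1}\iota.
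\]
Now use \eqref{eq:delta2} and $f-m=n/p$.
\end{proof}

\subsection{Three larger groups}
We complete the proof of Proposition~\ref{prop:exceptional}. Its formula is preserved by restriction to subgroups. By Skolem--Noether, every cyclic $p$-subgroup of $\Sn$ lies in one of the largest possible order. So three cases remain, each with $m=1$.

\medskip\noindent
{\bf The case $p=2$, $n=4$, $G=C_8$.} Here $64c_j=0$ for $j\ge1$. Taking $N=5$ and $r=6,2$ in \eqref{eq:rel} gives
\[
16c_1+10c_2=0,\qquad16c_1+10c_2+10c_3=0.
\]
Therefore $2c_3=0$, $8c_2=0$ and $4c_2=32c_1$. By \eqref{eq:sum}, $64\iota=64c_0=32c_1$. Hence
\[
\delta=-8\iota+4c_2+6c_3=56\iota .
\]

\medskip\noindent
{\bf The case $p=2$, $n=8$, $G=C_{16}$.} Taking $N=9$ and $r=0,4,12,10$ gives
\begin{align*}
256c_1+136c_2+10c_3+c_4&=0,\\
256c_1+136c_2+126c_3+126c_4&=0,\\
256c_1+136c_2+126c_3&=0,\\
256c_1+120c_2+36c_3&=0.
\end{align*}
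Subtracting the third equation from the second, first and fourth gives, in turn, $2c_4=0$, $8c_3=0$ and $64c_2=0$. Twice the fourth equation then gives $16c_2=512c_1$. By \eqref{eq:sum}, $1024c_0=-512c_1$. So $1024\iota=1024(c_0+c_1)=512c_1$, and
\[
\delta=-32\iota+16c_2+24c_3+28c_4=992\iota .
\]

\medskip\noindent
{\bf The case $p=3$, $n=18$, $G=C_{27}$.} Here $3^{11}c_j=0$ for $j\ge1$. Take $N=20$. By \eqref{eq:wilson}, for all $r$,
\[
B_1(20,r)\equiv-3^9\pmod{3^{10}},\qquad B_2(20,r)\equiv9\pmod{27}.
\]
Also $B_3(20,21)=0$ and $B_3(20,0)=1$. The relation for $r=21$ gives $81c_2=0$ and then $27c_2=3^{10}c_1$. Three times the relation for $r=0$ now gives $3c_3=0$. By \eqref{eq:sum}, $3^{11}\iota=3^{11}c_0=-3^{10}c_1$. Since $3^{12}\iota=0$, we obtain
\[
\delta=-\tfrac{81}2\iota+27c_2+36c_3=\bigl(-\tfrac{81}2-3^{11}\bigr)\iota=\tfrac12(3^{11}-81)\,\iota .
\]

\medskip
In each case this is the value asserted in Proposition~\ref{prop:exceptional}.\qed

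\begin{proof}[Proof of Theorem~\ref{thm:dual}]
By Lemma~\ref{lem:sylow} we may assume $F=G$. In case (1) the group is central, and Theorem~\ref{thm:lin} applies with trivial action on $L$.

In case (2), Proposition~\ref{prop:delta} gives $\delta=-\frac12f^2\iota$. Since $p^{f+1}\iota=0$, this equals $\frac12f^2(p^{f+1}-1)\iota$, and the coefficient is now an integer. Case (3) is Proposition~\ref{prop:exceptional} together with $p^{f+k}\iota=0$.

In case (4) we have $n=2$. Theorem~\ref{thm:lin} applies to the lattice $\ZZ\{1,i,j,k\}$ in the quaternions, with $\RR\otimes L=\mathbb H_{ad}$. It is shown in \cite[\S13]{BGHS}, for the formal group of a supersingular elliptic curve, that $\mathbb H_{ad}+44$ is a period. The integer $64$ is also a period \cite[Theorem A]{Duan}. Lemma~\ref{lem:forms} carries these statements over to $E$.
\end{proof}

\section{The duals of $E^{hF}$: failure of self-duality}\label{sec:failure}

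The first step works at every prime.

\begin{prop}\label{prop:conditional}
Let $G=C_{p^2}$, and suppose that $p^{f+1}\iota\ne0$ in $\Pic_G(E)$. If $n$ is not exceptional, then $E^{hF}$ is not self-dual for any finite $F\supseteq G$.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:p2}, $c_2$ has order exactly $p^m$. The restriction of $\iota$ to $C_p$ has order exactly $p^{f+1}$. Indeed, the transfer of $p^f$ times this restriction is
\[
p^fJ(\mathbb C[G/C_p])=p^f\bigl(p\iota-(p-1)c_2\bigr)=p^{f+1}\iota\ne0 .
\]

Suppose $E^{hF}$ is self-dual. Then so is $E^{hG}$, and the shift is even because $DE$ is even. By \eqref{eq:delta2}, there is an integer $t$ with $(m^2p/2)c_2=t\iota$. The class $c_2=J(1-x^p)$ restricts to zero on $C_p$, so $p^{f+1}\mid t$. Thus $p$ annihilates $(m^2p/2)c_2$, which means that $m-1\le v_p(m^2p/2)$. By \eqref{eq:exceptional}, $n$ is exceptional.
\end{proof}

We now verify the hypothesis at $p=2$. Let $G=C_4$ have generator $\gamma$. Let $C\subset G$ be the subgroup of order $2$, let $Q=G/C$, and let $\sigma$ be the sign representation. Then $c_2=[S^{2-2\sigma}\wedge E]$.

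\begin{thm}\label{thm:sharp}
Let $p=2$ and $n=2m$. Then $2^m(1-\sigma)$ is not a period for $C_4$. Hence $2^{n+1}\iota\ne0$, and the least period of $E^{hC_4}$ is $2^{n+3}$.
\end{thm}

The second sentence follows from the first by Lemma~\ref{lem:p2}. The proof of the first transports the slice differentials of \cite{HHR} to $E$, in the spirit of \cite{MSZ}. The work lies in showing that the last of these differentials stays nonzero.

\begin{proof}
By Lemma~\ref{lem:forms} we may replace $E$ by the model over $\FF_2$ of Beaudry, Hill, Shi and Zeng \cite[\S1.3]{BHSZ}. We regard it as a cofree genuine commutative $G$-ring spectrum. It has
\[
E_*=\ZZ_2[t_1,\gamma t_1,\dots,t_{m-1},\gamma t_{m-1},u^{\pm1},(\gamma u)^{\pm1}]^\wedge_\mm ,
\]
where $|t_i|=2(2^i-1)$, $|u|=2$, and $\gamma^2$ acts by $-1$ on each $t_i$ and on $u$. The ideal $\mm$ is generated by the $G$-orbits of the $t_i$ and of $u-\gamma u$. There is an equivariant homotopy ring map $BP^{((G))}\to E$ sending $t_i$ to $t_i$ for $i<m$, and $t_m$ to $u^{2^m-1}$.

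Write $\varrho_H$ for the real regular representation of $H$. Hahn and Shi \cite{HS} proved that Lubin--Tate theory is strongly even as a $C$-spectrum. That is, $\pi^C_{i\varrho_C-1}E=0$ and restriction gives $\pi^C_{i\varrho_C}E\cong E_{2i}$. They state this for the Honda group. It passes to our model by \eqref{eq:basechange}, since $\bar E$ has $E'$ as an equivariant retract and is itself an equivariant retract of $\prod E'$. By \cite{HM}, the odd $C$-slices of $E$ vanish and the $2i$-slice is $\Sigma^{i\varrho_C}H\underline{E_{2i}}$.

\medskip\noindent
{\bf Step 1. A spectral sequence.} For a genuine $G$-spectrum $X$, put $\Psi X=(\Phi^CX)^{tQ}$. This functor is exact and lax symmetric monoidal, and it receives a natural map from $\Phi^G$. Applying $\Psi$ to the regular slice filtration $P_{\ge s}E$ \cite{Ullman} gives a multiplicative spectral sequence with first page $\pi_*\Psi P^s_sE$. We will not need convergence.

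Any class in $\pi^G_{j\varrho_G}E$ gives a permanent cycle of slice degree $4j$. In particular, the norm $N_C^G$ of the class in $\pi^C_{\varrho_C}E$ refining $u$ gives an invertible permanent cycle $\nu$ of slice degree $4$.

\medskip\noindent
{\bf Step 2. The first page.} Odd slices contribute nothing. Suppose $s\equiv2\pmod4$. Then $\gamma^2=-1$ on $E_s$, so $E_s$ is a torsion-free module over the Gaussian integers. Hence $E_s/2$ is free over $\FF_2[Q]$. The spectrum $\Phi^CP^s_sE$ is bounded below, and each of its nonzero homotopy groups is isomorphic to $E_s/2$. So $\Psi P^s_sE=0$.

For $s=0$, the Tate orbit lemma \cite[Lemma I.2.1]{NS} gives $((HE_0)_{hC})^{tQ}=0$. Therefore
\[
\Psi P^0_0E\simeq\bigl((P^0_0E)^C\bigr)^{tQ}=(HE_0)^{tQ}.
\]
Thus the first page is $\widehat H^*(Q,E_0)[\nu^{\pm1}]$.

To compute it, put $\tau_i=t_iu^{1-2^i}$ and $y=\gamma u/u$. Then $E_0$ is the completion of $A=\ZZ_2[\tau_i,\gamma\tau_i,y^{\pm1}]$, where $1\le i<m$. We have $\gamma^2\tau_i=\tau_i$ and $\gamma y=-y^{-1}$. So $Q$ permutes the monomials up to sign. Those in the elements $\xi_i=\tau_i\cdot\gamma\tau_i$ are fixed, and the others span a free $\ZZ_2[Q]$-module. The ring $A$ is finite over the Noetherian ring $A^Q$, so completion is a flat base change over $A^Q$. It follows that
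\[
\widehat H^*(Q,E_0)=\FF_2[[\xi_1,\dots,\xi_{m-1}]][b^{\pm1}],
\]
where $b$ generates $\widehat H^{-2}(Q,\ZZ)$.

The map $E_0\to\widehat H^0(Q,E_0)$ given by $z\mapsto z\cdot\gamma z$ is a continuous ring homomorphism sending $\tau_i$ to $\xi_i$, so it is onto. It factors through the norm $E_0=\pi_0^CE\to\pi_0^GE$. Hence every power series in the $\xi_i$ is a permanent cycle.

\medskip\noindent
{\bf Step 3. The differentials.} Our spectral sequence receives a map from the one obtained by applying $\Phi^G$ to the slice filtration of $BP^{((G))}$. The latter has first page $\FF_2[b,f_1,f_2,\dots]$. Here $b=u_{2\sigma}/a_\sigma^2$, and $f_i$ is the class of $N_C^G(\bar t_i)$, in slice degree $4(2^i-1)$. The slice differentials theorem \cite[Theorem 9.9]{HHR} says that $b^{2^{i-1}}$ survives until it hits $f_i$; see also \cite{MSZ}.

By Step 2, the image on our first page of a class in $\pi^G_{j\varrho_G}E$ is determined by its underlying class. So $f_i$ maps to $\xi_i\nu^{2^i-1}$ for $i\le m$, where we set $\xi_m=1$.

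We claim that, for $1\le i\le m$, the page carrying the $i$th of these differentials is
\[
\FF_2[[\xi_i,\dots,\xi_{m-1}]][\nu^{\pm1},b^{\pm2^{i-1}}].
\]
For $i=1$ this is Step 2. For $i<m$ the element $\xi_i$ is not a zero divisor, so the homology of this page is the corresponding ring for $i+1$. Its power series and $\nu$ are permanent cycles, and $b^{2^i}$ survives until the next listed differential. So no other differential intervenes, and the claim follows by induction.

For $i=m$ we conclude that $b^{2^{m-1}}$ supports a nonzero differential, with target $\nu^{2^m-1}$.

\medskip\noindent
{\bf Step 4. Conclusion.} Suppose that $W=2^m(1-\sigma)$ is a period, with generator $w\colon S^W\to E$. The $G$-spectrum $S^W$ is connective, so $w$ lifts to $P_{\ge0}E$ and gives a permanent cycle. On the first page this cycle is $\bar w\,b^{2^{m-1}}$, where $\bar w\in\widehat H^0(Q,E_0)$ is the class of the underlying unit. The inverse of $\bar w$ is a permanent cycle by Step 2. Hence so is $b^{2^{m-1}}$, which contradicts Step 3.
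\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:converse}]
At $p=2$ the exceptional heights are $2$, $4$ and $8$. Sufficiency is Theorem~\ref{thm:dual}. Necessity follows from Proposition~\ref{prop:conditional} and Theorem~\ref{thm:sharp}.
\end{proof}

\begin{rem}[{\bf Odd primes}]
Theorem~\ref{thm:sharp} depends on the Real orientation and the slice differentials, for which we have no odd-primary replacement. If $2p^{f+2}$ is the least period of $E^{hC_{p^2}}$ at every height divisible by $p(p-1)$, then Proposition~\ref{prop:conditional} shows that the list in Theorem~\ref{thm:dual} is complete at $p$. We expect this to be the case, but it remains open.
\end{rem}

\end{document}
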